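\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tr}{\mathrm T}
\title{Adjoint waves, conserved quantities and generic escape to infinity in three-dimensional incompressible Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The long-time behaviour of typical solutions of the incompressible Euler
equations on the three-dimensional torus is considered. In each H\"older
space $C^s$, $s>1$ non-integer, an open and dense set of initial data is
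exhibited for which the norm of the solution tends to infinity, in finite
or infinite time and in both time directions. The total time spent by such
a solution in the ball of radius $R$ is $O(R^{17})$. In each Sobolev space
$W^{s,p}$ with integer $s>1+3/p$ and $p\ne2$, a generic solution either
breaks down or grows at an algebraic rate along a sequence of times.
Yudovich's conjecture on the generic loss of smoothness is thereby proved
in these spaces in three dimensions, without boundaries, symmetries or
proximity to a steady state. It follows that no conserved or monotone
quantity, however nonlocal or irregular, bounds these norms near any
initial datum. The proof uses asymptotic conservation laws generated by
short-wave solutions of the adjoint equations. Wherever the vorticity is
nonzero, the polarisation of these waves winds monotonically in time, and
the winding number is bounded by a power of the norm of the solution.
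\end{abstract}

\section{Introduction}\label{sec:intro}

An ideal incompressible fluid on the torus $\T^3=\R^3/(2\pi\mathbb Z)^3$ has
a velocity $u$ and a periodic pressure $P$ satisfying
\begin{equation}\label{eq:euler}
 u_t+(u\cdot\nabla)u+\nabla P=0,\qquad \nabla\cdot u=0,\qquad u|_{t=0}=u_0.
\end{equation}
The vorticity is $\omega=\nabla\times u$. Momentum, energy and helicity are
conserved. Olver \cite{Olver} conjectured that the classical conservation
laws and symmetries of \eqref{eq:euler} are the only ones, and Shevyakov
\cite{Shev} proved this for local currents and symmetries of every finite
order. Among regular invariants of all volume-preserving diffeomorphisms,
helicity is likewise unique \cite{EPT}.

None of the classical quantities controls a norm in which \eqref{eq:euler}
is well posed. The classifications leave open whether some other invariant,
nonlocal or of low regularity, confines the motion to bounded sets, at least
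in some part of phase space. The question addressed here is whether such
confinement occurs anywhere.

The expected answer is negative. Yudovich \cite{Yud} conjectured that
vorticity gradients grow without bound for a substantial set of ideal flows;
see \cite{MSY,DE}. In two dimensions, Koch \cite{Koch} showed that unbounded
Lagrangian deformation implies instability in H\"older norms, and growth
near stable steady states was established in \cite{Nad,MSY,DEJ}. Alazard and
Said \cite{AS} recently proved that $\|\nabla\omega\|_{L^p}$ is unbounded for
a dense $G_\delta$ set of vorticities in $W^{1,p}(\T^2)$, $p>2$, and obtained
the same conclusion in $H^s$. Their proof shows that the gradient of the
flow map is unbounded for every nontrivial solution. It uses the rotation
angle of that gradient, which has no real-valued counterpart in three
dimensions.

In three dimensions, growth is known for particular solutions. These include
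shear flows \cite{BT} and solutions that break down in finite time, from
$C^{1,\alpha}$ data \cite{Elg} and from smooth data \cite{OAI,ABC}. Khesin,
Kuksin and Peralta-Salas \cite{KKP} proved that the flow is not mixing in
H\"older topologies. These results do not describe the behaviour of solutions
near an arbitrary datum.

The first result, Theorem~\ref{thm:holder}, concerns H\"older spaces. An
explicit condition on the datum at one point forces the norm of the solution
to tend to infinity. The condition holds on an open and dense set, the
conclusion is a limit and not only an upper limit, and the time spent in each
ball is estimated. In particular, all steady, periodic, quasi-periodic and
recurrent solutions lie in a closed nowhere dense set.

The second result, Theorem~\ref{thm:sobolev}, concerns $W^{s,p}$ with $p\ne2$.
Its case $s=2$, $p>3$ is the three-dimensional analogue of the main theorem
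of \cite{AS}, with an algebraic rate.

The third result, Corollary~\ref{cor:integrals}, returns to conserved
quantities. None of them is coercive near any datum. On the other hand, on
each Sobolev ball there are enough continuous nonlocal first integrals to
separate a generic orbit from every other point.

Several ingredients are classical. The short-wave equations are the adjoint
form of those in \cite{CC,FV,LH}, and belong to the transverse characteristic
family of \cite{Shev}. The stretching estimate below is of the type used in
\cite{FV,Koch}. The detection of irreversibility through the singular part of
a solution goes back to Shnirelman \cite{Shn}, in two dimensions. The
unboundedness of oscillating multipliers on $L^p$ is due to H\"ormander
\cite{Hor}, and the Baire argument follows \cite{Hani,AS}. The new step is a
monotonicity property of the wave polarisation. It holds along every particle
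path with nonzero vorticity and yields growth even if the gradient of the
flow map stays bounded.

Section~\ref{sec:results} states the results. The asymptotic conservation
laws are derived in Section~\ref{sec:adjoint}, and the stretching and winding
estimates in Section~\ref{sec:winding}. The three results are then proved in
Sections~\ref{sec:holder}--\ref{sec:integrals}.

\section{Phase spaces and principal results}\label{sec:results}

\subsection{Phase spaces}

The phase space $X$ consists of the divergence-free fields in one of the spaces
\[
 C^s(\T^3),\quad s>1,\ s\notin\mathbb N;\qquad\qquad
 W^{s,p}(\T^3),\quad s\in\mathbb N,\ 1<p<\infty,\ s>1+3/p.
\]
In the H\"older case put $p=\infty$. In both cases $\sigma=s-3/p>1$, and $p'$
is the conjugate exponent. The following standard facts are used
\cite{EM,BB,KP,BCD}.
\begin{itemize}
\item Each $u_0\in X$ has a unique maximal solution, locally bounded in $X$ and
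continuous in $C^1$. Its interval of existence is called the \emph{lifespan}.
There are $c_0,C_0>0$ such that the solution exists and satisfies
\begin{equation}\label{eq:lwp}
 \|u(t+\tau)\|_X\le C_0\|u(t)\|_X\qquad\text{for }|\tau|\le c_0/\|u(t)\|_X.
\end{equation}
\item Two solutions satisfy
$\|u(t)-v(t)\|_{L^2}\le\|u_0-v_0\|_{L^2}\exp\int_0^t\|\nabla u\|_{L^\infty}$.
By interpolation, solutions that are uniformly bounded in $X$ on $[0,t]$
converge in $C([0,t];C^1)$ when their data converge in $L^2$.
\item The flow map $\eta$ satisfies Cauchy's formula
$\omega(t,\eta(t,a))=\nabla\eta(t,a)\,\omega_0(a)$.
\item In the Sobolev case the solution map $\Phi_t$ is a continuous local flow
on $X$. This is needed only in Corollary~\ref{cor:integrals}(ii).
\end{itemize}

The \emph{spectrum} of a function is the support of its Fourier transform.
Let $\cT$ be the space of divergence-free Schwartz fields on $\R^3$ with
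spectrum in $\mathbb A=\{\frac14\le|\xi|\le4\}$. For a periodic field $v$ and
a Schwartz field $\psi$, put
\begin{equation}\label{eq:pairing}
 \langle v,\psi\rangle_{a,\lambda}
 =\lambda^\sigma\int_{\R^3}v(a+x/\lambda)\cdot\psi(x)\dd x .
\end{equation}

\subsection{Escape to infinity in H\"older spaces}

A field $v\in C^s$ is \emph{$\delta$-rough at $a$} if
\begin{equation}\label{eq:rough}
 \limsup_{\lambda\to\infty}|\langle v,\psi\rangle_{a,\lambda}|
 \ge\delta\|\psi\|_{L^1}\qquad\text{for all }\psi\in\cT.
\end{equation}
Let $\cO$ be the set of $u_0\in X$ that are $\delta$-rough, for some
$\delta>0$, at some point $a$ with $\omega_0(a)\ne0$.

\begin{theorem}[H\"older data]\label{thm:holder}
Let $X$ be the H\"older space of non-integer order $s>1$, and put
\[
 \kappa=\frac{6s+11}{2s-1}<17 .
\]
The set $\cO$ is open and dense in $X$. For $u_0\in\cO$, the norm $\|u(t)\|_X$
tends to infinity at both ends of the lifespan, whether they are finite or
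infinite. Moreover, for every $R>0$,
\begin{equation}\label{eq:time}
 \bigl|\{t:\|u(t)\|_X\le R\}\bigr|\le\frac{C_s}{|\omega_0(a)|}
 \Bigl(\frac R\delta\Bigr)^{\kappa}.
\end{equation}
In particular, $\sup_{0\le\tau\le t}\|u(\tau)\|_X\ge
c_s\delta\,(|\omega_0(a)|t)^{1/\kappa}$ for every $t>0$ in the lifespan.
\end{theorem}

\subsection{Generic growth in Sobolev spaces}

\begin{theorem}[Sobolev data]\label{thm:sobolev}
Let $X$ be the Sobolev space $W^{s,p}$ with $p\ne2$. There is
$\gamma=\gamma(s,p)>0$ such that the data whose solutions exist for all
$t\ge0$ and satisfy $\|u(t)\|_X=O(t^\gamma)$ form a meagre subset of $X$.
\end{theorem}

\subsection{Conserved quantities}

\begin{corollary}\label{cor:integrals}
\emph{(i)} Let $X$ be as in either theorem. Let $I:X\to(-\infty,+\infty]$ be
any function that is non-increasing along solutions and whose sublevel sets
$\{I\le c\}$, $c\in\R$, are bounded. Then $I=+\infty$ on $\cO$ in the
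H\"older case, and on a residual set in the Sobolev case.

\emph{(ii)} In the Sobolev case there is a residual set $\mathcal R\subset X$
with the following property. Let $B=\{\|\cdot\|_X<R\}$, let
$u_0\in B\cap\mathcal R$, and let $v_0\in B$ lie off the orbit of $u_0$. Then
there is a bounded continuous $I:X\to\R$, constant along every solution arc
contained in $B$, with $I(u_0)\ne I(v_0)$.
\end{corollary}

\subsection{Plan of the proofs}

One fluid particle is followed. The adjoint of the linearised equations, with
coefficients frozen at that particle, is solved by the Fourier transform.
Each of its solutions gives a quantity that is conserved in the limit of
short wavelength. The norm $\|u(t)\|_X$ therefore bounds the adjoint
evolution as a multiplier on $L^{p'}$.

The symbol of this multiplier is a matrix in $SL(2,\R)$ that depends on the
direction of the wave vector. It is the identity for wave vectors orthogonal
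to the vorticity, and it rotates monotonically in time for the others. Its
variation along an arc of directions is thus at least the accumulated angle.
For $p=\infty$ that variation is bounded by the multiplier norm, and a
comparison of the two bounds gives \eqref{eq:time}. For finite $p\ne2$ an
interpolated form of the last bound is used.

\section{Adjoint waves and asymptotic conservation laws}\label{sec:adjoint}

\subsection{The frozen adjoint equations}

Fix a solution $u$ and a label $a$, and write
\[
 a_t=\eta(t,a),\qquad F=\nabla\eta(t,a),\qquad
 A=\dot FF^{-1}=\nabla u(t,a_t),\qquad G=F^\Tr F,\qquad\Omega=\omega_0(a).
\]
Here $A_{ij}=\partial_ju_i$, $F(0)=\mathrm I$ and $\det F=1$. Since
$(A-A^\Tr)v=\omega\times v$, Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
 F^\Tr(A-A^\Tr)Fv=\Omega\times v .
\end{equation}
The adjoint of the Euler equations linearised at the affine field $Ax$ on
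$\R^3$ is
\begin{equation}\label{eq:adjoint}
 \psi_t+(Ax\cdot\nabla)\psi-A^\Tr\psi+\nabla\psi^0=0,\qquad\nabla\cdot\psi=0.
\end{equation}
Put $\psi(t,x)=FZ(t,F^{-1}x)$. Then $\psi_t+(Ax\cdot\nabla)\psi=A\psi+FZ_t$,
and by \eqref{eq:cauchy} the system becomes
\begin{equation}\label{eq:Z}
 GZ_t+\Omega\times Z+\nabla Z^0=0,\qquad\nabla\cdot Z=0 .
\end{equation}
After the Fourier transform, \eqref{eq:Z} is a linear ordinary differential
equation for $\widehat Z(t,\xi)\in\xi^\perp$, with coefficients smooth in
$\xi\ne0$. Hence a value $Z(t)\in\cT$ prescribed at any one time determines a
solution in $\cT$ with constant spectrum. Such a solution, and the
corresponding $\psi$, is called an \emph{adjoint wave}. Note that
$\psi(0)=Z(0)$, and that the spectrum of $\psi(t)$ is the image of that of $Z$
under $F(t)^{-\Tr}$.

\subsection{Conservation at short wavelength}

\begin{lemma}[Asymptotic conservation]\label{lem:cons}
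Let $\varsigma>1$ be non-integer and $\|u\|_{C^\varsigma}\le K$ on $[0,t]$.
For every adjoint wave and every $\lambda\ge1$,
\[
 \bigl|\langle u(t),\psi(t)\rangle_{a_t,\lambda}
      -\langle u_0,\psi(0)\rangle_{a,\lambda}\bigr|
 \le CK^2\lambda^\sigma\bigl(\lambda^{-\varsigma-1}+\lambda^{1-2\varsigma}\bigr)
 \int_0^t\!\!\int(1+|x|)^{2\varsigma}|\nabla\psi|\dd x\dd\tau .
\]
\end{lemma}
\begin{proof}
The spectrum of $\psi$ avoids the origin, so $\psi$ and its derivatives
annihilate polynomials. Put $v(t,x)=u(t,a_t+x/\lambda)-u(t,a_t)$ and
$Q(t)=\int v\cdot\psi$. Since $\dot a_t=u(t,a_t)$, equations \eqref{eq:euler} give
\[
 \dot Q=\int v\cdot\psi_t+\lambda\int v_jv_i\,\partial_j\psi_i .
\]
Write $v=Ax/\lambda+r$, so that $\nabla\cdot r=0$. The polynomial terms drop
out, and $\int r_j(Ax)_i\partial_j\psi_i=-\int r\cdot A^\Tr\psi$. Therefore,
by \eqref{eq:adjoint},
\[
 \dot Q=\int r\cdot\bigl(\psi_t+(Ax\cdot\nabla)\psi-A^\Tr\psi\bigr)
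       +\lambda\int r_jr_i\,\partial_j\psi_i
       =\lambda\int r_jr_i\,\partial_j\psi_i .
\]
By Taylor's formula $r=r_1+r_2$, where $r_1$ is a polynomial containing only
terms of degrees $2,\dots,\lfloor\varsigma\rfloor$, and
\[
 |r_1|\le CK\lambda^{-2}(1+|x|)^\varsigma,\qquad
 |r_2|\le CK\lambda^{-\varsigma}|x|^\varsigma .
\]
The term quadratic in $r_1$ is a polynomial and drops out. The remaining
terms give the stated bound.
\end{proof}

For a Schwartz field $\psi$, let
$\psi^{(\lambda)}(x)=\sum_{n\in\mathbb Z^3}\psi(x+2\pi\lambda n)$.

\begin{lemma}[Size of the pairing]\label{lem:size}
If the spectrum of a Schwartz field $\psi$ lies in $\{|\xi|\ge k\}$, then
\[
 |\langle v,\psi\rangle_{a,\lambda}|\le
 Ck^{-s}\|v\|_X\|\psi^{(\lambda)}\|_{L^{p'}(\lambda\T^3)} .
\]
The last norm is at most $\|\psi\|_{L^1}$ if $p=\infty$. In general it tends
to $\|\psi\|_{L^{p'}}$ as $\lambda\to\infty$, uniformly on bounded subsets of
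the Schwartz space.
\end{lemma}
\begin{proof}
Let $\widehat\varphi$ be smooth, compactly supported in the open unit ball and
equal to one near the origin, and put $\varphi_\mu=\mu^3\varphi(\mu\,\cdot)$.
Taylor's formula gives $\|v-\varphi_\mu*v\|_{L^p(\T^3)}\le C\mu^{-s}\|v\|_X$.
For $\mu=k\lambda$ the field $\varphi_\mu*v$ does not contribute to
\eqref{eq:pairing}. H\"older's inequality on $\lambda\T^3$ gives the estimate.
The last two assertions follow from the triangle inequality and the rapid
decay of $\psi$.
\end{proof}

A positive measurable function $\cN$ is said to \emph{control the adjoint
waves} at the label $a$ if, for every $t\ge0$ in the lifespan,
\begin{equation}\label{eq:control}
 \|\psi(0)\|_{L^{p'}}\le\cN(t)\,k^{-s}\|\psi(t)\|_{L^{p'}}
\end{equation}
whenever $\psi$ is an adjoint wave and the spectrum of $\psi(t)$ lies in
$\{|\xi|\ge k\}$. On separating real and imaginary parts, \eqref{eq:control}
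extends to complex waves with an extra factor $2$.

\section{Stretching and winding}\label{sec:winding}

\subsection{The amplitude equation}

Choose a positively oriented orthonormal frame $e_1,e_2,e_3$. For $\xi_3>0$
put $\theta=(\xi_1/\xi_3,\xi_2/\xi_3)$, and let $E(\theta)$ be the $3\times2$
matrix with columns $e_1-\theta_1e_3$ and $e_2-\theta_2e_3$. These span
$\xi^\perp$, and their cross product is $\xi/\xi_3$. Define
\[
 \cG=E^\Tr GE,\qquad\chi=\Omega\cdot\xi/\xi_3,\qquad
 J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Write $\widehat Z=Ey$ with $y\in\mathbb C^2$. Since
$E^\Tr(\Omega\times Ey)=-\chi Jy$, multiplication of \eqref{eq:Z} by $E^\Tr$
gives $\cG\dot y=\chi Jy$. Thus $m=Jy$ satisfies
\begin{equation}\label{eq:amp}
 \dot m=\chi J\cG^{-1}m .
\end{equation}
Let $M(t,\theta)$ be the fundamental matrix of \eqref{eq:amp}, with
$M(0,\theta)=\mathrm I$. The coefficient matrix is real and trace-free, so
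$M\in SL(2,\R)$.

\begin{lemma}[Stretching]\label{lem:stretch}
If $\cN$ controls the adjoint waves, then
$\|F(t)^{-1}\|^{s-1/2}\le C\cN(t)$. In particular,
\begin{equation}\label{eq:stretch}
 \cN(t)\ge c,\qquad\|F(t)\|\le C\cN(t)^{4/(2s-1)} .
\end{equation}
\end{lemma}
\begin{proof}
Fix $t$ and choose $e_3$ with $k:=|F^{-\Tr}e_3|=\|F^{-1}\|$. Let $S$ be the map
$\widehat Z(t,e_3)\mapsto\widehat Z(0,e_3)$ of the plane $e_3^\perp$. It
preserves area, because $\det M=1$. Apply \eqref{eq:control} to the wave with
\[
 \widehat Z(t,\xi)=\phi\bigl((\xi-e_3)/\rho\bigr)E(\theta)y,
\]
where $\phi$ is a fixed bump function and $y\in\R^2$. For small $\rho$ the
spectrum of $\psi(t)$ lies in $\{|\xi|\ge k/2\}$. All symbols involved are
smooth at $e_3$. Hence, as $\rho\to0$, the ratio
$\|\psi(0)\|_{L^{p'}}/\|\psi(t)\|_{L^{p'}}$ tends to $|Sv|/|Fv|$, where
$v=E(0)y$. Consequently $|Sv|\le C\cN k^{-s}|Fv|$ on $e_3^\perp$.

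The matrix $F$ multiplies areas in $e_3^\perp$ by
$|Fe_1\times Fe_2|=|F^{-\Tr}e_3|=k$. Thus $SF^{-1}$ has determinant of modulus
$1/k$ on $F(e_3^\perp)$, and $k^{-1/2}\le C\cN k^{-s}$. Finally, $\det F=1$
implies $\|F^{-1}\|\ge1$ and $\|F\|\le\|F^{-1}\|^2$, which gives
\eqref{eq:stretch}.
\end{proof}

\subsection{Monotone rotation}

Assume now that $\Omega\ne0$ and take $e_2=\Omega/|\Omega|$, so that
$\chi=|\Omega|\theta_2$. Write $M_t(\vartheta)=M(t,(0,\vartheta))$.

\begin{lemma}[Winding]\label{lem:wind}
With an absolute constant $C$,
\[
 |\Omega|\int_0^t\|F(\tau)\|^{-2}\dd\tau
 \le C\Bigl(1+\int_0^1\|\partial_\vartheta M_t(\vartheta)\|\dd\vartheta\Bigr).
\]
\end{lemma}
\begin{proof}
Let $\beta(t,\vartheta)$ be the polar angle of the first column $m$ of
$M_t(\vartheta)$. Let $\alpha(t,\vartheta)$ be the angle of the rotation in
the polar decomposition $M_t=R_\alpha\Sigma$, with $\Sigma$ positive definite.
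Both are chosen continuous in $(t,\vartheta)$ and zero at $t=0$. A positive
definite matrix turns each vector by less than $\pi/2$, so
$|\alpha-\beta|<\pi/2$. Since $M_t(0)=\mathrm I$ for all $t$, one has
$\alpha(t,0)=0$.

By \eqref{eq:amp},
\[
 \dot\beta=-\chi\,\frac{m\cdot\cG^{-1}m}{|m|^2}.
\]
At $\vartheta=1$ one has $\chi=|\Omega|$ and $\|\cG\|\le2\|F\|^2$. Therefore
\[
 |\alpha(t,1)|\ge\frac{|\Omega|}2\int_0^t\|F\|^{-2}\dd\tau-\frac\pi2 .
\]
On the other hand,
\[
 M_{11}+M_{22}+\mathrm i(M_{21}-M_{12})=(\operatorname{tr}\Sigma)\,e^{\mathrm i\alpha},
 \qquad\operatorname{tr}\Sigma\ge2 .
\]
Hence $|\partial_\vartheta\alpha|\le C\|\partial_\vartheta M_t\|$. Integration
over $0\le\vartheta\le1$ completes the proof.
\end{proof}

\subsection{Variation of a homogeneous multiplier}

\begin{lemma}[Multiplier bound]\label{lem:mult}
Let $\cN$ control the adjoint waves, and let $b$ be smooth with compact
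support in $\mathbb A\cap\{\xi_3>0\}$. Each entry of $b(\xi)M(t,\theta(\xi))$
is a Fourier multiplier on $L^{p'}(\R^3)$ of norm at most
$C_b\,\cN(t)\|F(t)\|^{s+1}$.
\end{lemma}
\begin{proof}
For a Schwartz function $f$ with values in $\mathbb C^2$, take the wave with
$\widehat Z(t)=bEJ^{-1}\widehat f$. The symbol $bE$ has an integrable kernel,
so $\|\psi(t)\|_{L^{p'}}\le C_b\|F\|\,\|f\|_{L^{p'}}$. The spectrum of
$\psi(t)$ lies in $\{|\xi|\ge1/(4\|F\|)\}$. The first two components of
$\widehat\psi(0)$ are $y(0)=J^{-1}bM^{-1}\widehat f$. Thus \eqref{eq:control}
bounds the multiplier $bM^{-1}$. Since $\det M=1$, the entries of $M^{-1}$ are
those of $M$ up to order and sign.
\end{proof}

Fix a nonzero function $g\ge0$ in $C_c^\infty((\frac12,1))$.

\begin{lemma}[Variation and kernel]\label{lem:kernel}
Let $\mu\in C_c^\infty((-1,2))$ and
\[
 K(x,y)=\iint\mu(\xi_2/\xi_3)\,g(\xi_3)\,e^{\mathrm i(x\xi_2+y\xi_3)}\dd\xi_2\dd\xi_3 .
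\]
Then $\|\mu'\|_{L^1}\le C\|K\|_{L^1}$. For $1<q<2$ and every $L\ge1$,
\begin{equation}\label{eq:kernel}
 \|\mu'\|_{L^1}\le C\bigl(L^{2/q'}\|K\|_{L^q}+L^{-1}\|\mu''\|_{L^\infty}\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Put $\Psi(y)=\int rg(r)e^{\mathrm iry}\dd r$ and
$\widehat\mu(\nu)=\int\mu(\vartheta)e^{-\mathrm i\nu\vartheta}\dd\vartheta$.
The substitution $\xi_2=r\vartheta$, $\xi_3=r$ gives
\[
 K(x,y)=\int\mu(\vartheta)\Psi(x\vartheta+y)\dd\vartheta,\qquad
 K(x,-x\vartheta)=\int rg(r)\,\widehat\mu(-xr)\,e^{-\mathrm ixr\vartheta}\dd r .
\]
Multiply the second formula by $x$, integrate in $x$ and put $\nu=-xr$.
Fourier inversion yields
\begin{equation}\label{eq:slice}
 \int_\R xK(x,-x\vartheta)\dd x
 =2\pi\mathrm i\Bigl(\int\frac{g(r)}r\dd r\Bigr)\mu'(\vartheta).
\end{equation}
The substitution $y=-x\vartheta$ has $|\dd y|=|x|\dd\vartheta$. Integration of
the modulus of \eqref{eq:slice} in $\vartheta$ therefore proves the first claim.

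For the second, split the integral in \eqref{eq:slice} at $|x|=L$. By the
inequalities of Minkowski and H\"older, the $L^q(\dd\vartheta)$ norm of the
inner part is at most
\[
 \int_{|x|\le L}|x|^{1/q'}\|K(x,\cdot)\|_{L^q}\dd x\le L^{2/q'}\|K\|_{L^q}.
\]
The function $\Psi$ is the second derivative of a Schwartz function. Two
integrations by parts give $|K(x,y)|\le C|x|^{-3}\|\mu''\|_{L^\infty}$, so the
outer part is at most $CL^{-1}\|\mu''\|_{L^\infty}$. Integration over
$-1<\vartheta<2$ gives \eqref{eq:kernel}.
\end{proof}

\subsection{Growth of a controlling function}

\begin{proposition}\label{prop:growth}
Let $\Omega\ne0$ and let $\cN$ control the adjoint waves.

\emph{(i)} If $p=\infty$, then for all $t\ge0$ in the lifespan
\begin{equation}\label{eq:main}
 |\Omega|\int_0^t\cN(\tau)^{-8/(2s-1)}\dd\tau\le C_s\,\cN(t)^{(6s+3)/(2s-1)} .
\end{equation}

\emph{(ii)} If $1<p<\infty$, $p\ne2$, and $\cN$ is non-decreasing, then
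$\cN(t)\ge ct^{\gamma_0}$ for $t\ge1$ in the lifespan. The exponent
$\gamma_0>0$ depends only on $s$ and $p$, and $c>0$ also depends on $|\Omega|$.
\end{proposition}
\begin{proof}
Fix $b_0\in C_c^\infty((-1,2))$ equal to one on $[0,1]$. In
Lemma~\ref{lem:mult} choose $b$ with
$b(0,\xi_2,\xi_3)=b_0(\xi_2/\xi_3)g(\xi_3)$. Let $\mu$ be an entry of $b_0M_t$,
and let $K$ be the kernel of Lemma~\ref{lem:kernel}.

(i) The norm of a multiplier on $L^1$ is the $L^1$ norm of its kernel.
Integration of the three-dimensional kernel over $x_1$ restricts the symbol to
$\xi_1=0$ and gives a constant multiple of $K$. Thus
$\|K\|_{L^1}\le C\cN\|F\|^{s+1}$. By Lemmas~\ref{lem:wind}
and~\ref{lem:kernel}, and since $\cN\ge c$ and $\|F\|\ge1$,
\begin{equation}\label{eq:mainF}
 |\Omega|\int_0^t\|F(\tau)\|^{-2}\dd\tau\le C\cN(t)\|F(t)\|^{s+1}.
\end{equation}
Substitution of \eqref{eq:stretch} on both sides gives \eqref{eq:main}.

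(ii) Put $N=\cN(t)+2$ and $q=\min(p,p')$. Below, $n$ denotes an exponent
depending only on $s$, chosen large enough for all the bounds.

By de Leeuw's theorem \cite{dL}, the restriction of a continuous multiplier on
$L^{p'}(\R^3)$ to a plane through the origin is a multiplier on $L^{p'}(\R^2)$
of no larger norm. By duality it is also a multiplier on $L^q$. Apply it to a
fixed Schwartz function whose transform equals one on its support. With
Lemmas~\ref{lem:stretch} and~\ref{lem:mult}, this gives $\|K\|_{L^q}\le CN^n$.

The supremum of a multiplier is bounded by its norm. Lemma~\ref{lem:mult},
with a larger cutoff $b$, therefore bounds $M_\tau(\vartheta)$ and its inverse
by a power of $N$, for $\tau\le t$ and $-1\le\vartheta\le2$. By
Lemma~\ref{lem:stretch}, the same is true of the first two
$\vartheta$-derivatives of $H=\chi J\cG^{-1}$. The variation of constants formula
\[
 \partial_\vartheta M_t=M_t\int_0^tM_\tau^{-1}(\partial_\vartheta H)M_\tau\dd\tau
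\]
and its $\vartheta$-derivative then give $\|\mu''\|_{L^\infty}\le Ct^2N^n$.

Lemma~\ref{lem:wind} and \eqref{eq:kernel} now imply
\[
 tN^{-n}\le CN^n\bigl(L^{2/q'}+t^2/L\bigr)\qquad(L\ge1).
\]
For $L=2CtN^{2n}$ the last term is absorbed on the left. Since $2/q'<1$, it
follows that $t^{1-2/q'}\le C'N^{4n}$. Here $1-2/q'=|1-2/p|>0$, and
$N\le C\cN(t)$ by \eqref{eq:stretch}.
\end{proof}

\section{H\"older data}\label{sec:holder}

Theorem~\ref{thm:holder} is proved here, so $p=\infty$ and $\sigma=s$. Let
$\mathcal P$ be the multiplier with symbol
$\phi(\xi)(\mathrm I-\xi\xi^\Tr/|\xi|^2)$, where $\phi$ is smooth, real and
even, equal to one on $\mathbb A$, and supported in $\{\frac18<|\xi|<8\}$. It
is self-adjoint, has an integrable kernel, produces divergence-free fields,
and is the identity on $\cT$.

\emph{Step 1: openness.} By Lemma~\ref{lem:size},
\begin{equation}\label{eq:unif}
 |\langle v,\psi\rangle_{a,\lambda}|\le C\|v\|_X\|\psi\|_{L^1}\qquad(\psi\in\cT).
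\end{equation}
A perturbation of norm $\varepsilon$ of a $\delta$-rough field is therefore
$(\delta-C\varepsilon)$-rough at the same point. The condition
$\omega_0(a)\ne0$ is also open.

\emph{Step 2: density.} Let $u_0\in X$ and fix $a$. After a small smooth
perturbation, $\omega_0(a)\ne0$. By \eqref{eq:unif} and separability of $L^1$,
there is a sequence $\lambda\to\infty$ along which
$\langle u_0,\psi\rangle_{a,\lambda}$ tends to a limit $\ell(\psi)$ for every
$\psi\in\cT$.

Choose a countable family $\mathcal F\subset C_c^\infty(\R^3;\R^3)$ of fields
with $|f|\le1$, invariant under $f\mapsto-f$, such that
$\sup_{f\in\mathcal F}\int f\cdot\psi=\|\psi\|_{L^1}$ for all $\psi\in L^1$.
List it as a sequence $f_j$ in which each member occurs infinitely often, and
put $W_j=\mathcal Pf_j$. Then $\|W_j\|_{L^\infty}\le C$. Select $\lambda_j$ from
the above sequence so that $\lambda_{j+1}\ge100\lambda_j$ and
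\[
 |W_j^{(\lambda_j)}-W_j|\le1/j\qquad\text{on }[-\pi\lambda_j,\pi\lambda_j]^3 .
\]
Define
\begin{equation}\label{eq:w}
 w(x)=\sum_j\lambda_j^{-s}\,W_j^{(\lambda_j)}\bigl(\lambda_j(x-a)\bigr).
\end{equation}
The $j$th term is periodic, divergence-free and bounded by $C\lambda_j^{-s}$,
and its frequencies have modulus between $\lambda_j/8$ and $8\lambda_j$. By
the Littlewood--Paley characterisation of H\"older spaces, $w$ and the partial
sums of \eqref{eq:w} have norm at most $C$ in $X$.

For $\psi\in\cT$, only the $j$th term contributes at the scale $\lambda_j$, so
\[
 \langle w,\psi\rangle_{a,\lambda_j}=\int W_j^{(\lambda_j)}\cdot\psi
 =\int f_j\cdot\psi+o(1).
\]
Thus $\ell(\psi)\pm\delta\int f\cdot\psi$ are limit points of
$\langle u_0+\delta w,\psi\rangle_{a,\lambda_j}$ for every $f\in\mathcal F$.
Hence $u_0+\delta w$ is $\delta$-rough at $a$. For small $\delta>0$ its
vorticity at $a$ is nonzero, and it belongs to $\cO$.

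\emph{Step 3: control of the adjoint waves.} Let $u_0$ be $\delta$-rough at
$a$, and let the spectrum of $\psi(t)$ lie in $\{|\xi|\ge k\}$. For
$\varsigma=s$, the error in Lemma~\ref{lem:cons} tends to zero. By
\eqref{eq:rough} and Lemma~\ref{lem:size},
\[
 \delta\|\psi(0)\|_{L^1}
 \le\limsup_{\lambda\to\infty}|\langle u(t),\psi(t)\rangle_{a_t,\lambda}|
 \le Ck^{-s}\|u(t)\|_X\|\psi(t)\|_{L^1}.
\]
Thus $\cN(t)=C\|u(t)\|_X/\delta$ controls the adjoint waves. This function is
lower semicontinuous, hence measurable.

\emph{Step 4: time spent in a ball.} Let $\mathcal I_R$ be the set of $t\ge0$
in the lifespan with $\|u(t)\|_X\le R$. For $t\in\mathcal I_R$, inequality
\eqref{eq:main} gives
\[
 |\Omega|\,\bigl|\mathcal I_R\cap[0,t]\bigr|\,(R/\delta)^{-8/(2s-1)}
 \le C(R/\delta)^{(6s+3)/(2s-1)} .
\]
Letting $t$ tend to $\sup\mathcal I_R$ proves \eqref{eq:time} for positive
times. Negative times are covered by the symmetry $u(t)\mapsto-u(-t)$, which
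preserves $\cO$. The lower bound for the supremum follows by taking
$R=\sup_{[0,t]}\|u\|_X$.

By \eqref{eq:lwp}, each $t\in\mathcal I_R$ begins an interval of length $c_0/R$
contained in $\mathcal I_{C_0R}$. The latter set has finite measure, so
$\mathcal I_R$ is bounded. For the same reason $\mathcal I_R$ does not approach
a finite end of the lifespan. Hence $\|u(t)\|_X\to\infty$, and
Theorem~\ref{thm:holder} is proved.\hfill$\square$

\medskip
The theorem also has a consequence for smooth solutions. Let $u_0$ be smooth
with $\omega_0(a)\ne0$, let $\delta$ be small, and let $w_j$ be the partial
sums of \eqref{eq:w}. Suppose that the solutions with the smooth data
$u_0+\delta w_j$ all have norm at most $R$ on $[0,T]$. Then so does the
solution with datum $u_0+\delta w$, and \eqref{eq:time} applies. Thus some
smooth datum within $C\delta$ of $u_0$ has a solution whose norm exceeds $R$
before the time $C|\omega_0(a)|^{-1}(R/\delta)^\kappa$.

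\section{Sobolev data}\label{sec:sobolev}

Theorem~\ref{thm:sobolev} is proved here. Fix $0<\gamma<\gamma_0$, with
$\gamma_0$ as in Proposition~\ref{prop:growth}(ii). Let $\mathcal A_N$ be the
set of data whose solutions exist for $t\ge0$ and satisfy
$\|u(t)\|_X\le N(1+t)^\gamma$. By stability in $C^1$ and weak lower
semicontinuity of the norm, $\mathcal A_N$ is closed. It suffices to show that
it has empty interior.

Suppose that $\mathcal A_N$ contains the ball of radius $r$ about $u_0$. After
moving the centre and reducing $r$, one has $\omega_0(a)\ne0$ for some $a$.
For $f\in C_c^\infty(\R^3;\R^3)$ with $\|f\|_{L^p}\le1$, put $W=\mathcal Pf$ and
\[
 u_0^\lambda(x)=u_0(x)+\delta\lambda^{-\sigma}W^{(\lambda)}\bigl(\lambda(x-a)\bigr).
\]
As $\lambda\to\infty$, the norm of the added term is at most $C\delta+o(1)$,
with $C$ independent of $f$. Take $\delta=r/(2C)$, so that
$u_0^\lambda\in\mathcal A_N$ for large $\lambda$. Since $\sigma>1$, the data
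tend to $u_0$ in $C^1$. The solutions $u^\lambda$ therefore tend to $u$ in
$C([0,t];C^1)$ for each $t$. The matrices $F^\lambda,\dot F^\lambda$ and the
vector $\Omega^\lambda$ associated with the label $a$ converge accordingly.

Let $\psi$ be an adjoint wave for $u$, with the spectrum of $\psi(t)$ in
$\{|\xi|\ge k\}$. Let $\psi^\lambda$ be the adjoint wave for $u^\lambda$ with
the same value $Z(t)$. By continuous dependence for the Fourier transform of
\eqref{eq:Z}, $\psi^\lambda\to\psi$ in the Schwartz space, uniformly on
$[0,t]$. For large $\lambda$ the spectrum of $\psi^\lambda(t)$ lies in
$\{|\xi|\ge k/2\}$.

Choose a non-integer $\varsigma<\sigma$ with $\varsigma>\sigma-1$ and
$2\varsigma>\sigma+1$. Then $X\subset C^\varsigma$, and the error in
Lemma~\ref{lem:cons} for $u^\lambda$ tends to zero. Together with
Lemma~\ref{lem:size}, this gives
\begin{equation}\label{eq:sob}
 \limsup_{\lambda\to\infty}|\langle u_0^\lambda,\psi^\lambda(0)\rangle_{a,\lambda}|
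 \le CN(1+t)^\gamma k^{-s}\|\psi(t)\|_{L^{p'}} .
\end{equation}
For a smooth periodic field $v$, the pairing
$\langle v,\psi^\lambda(0)\rangle_{a,\lambda}$ tends to zero, because all
moments of $\psi^\lambda(0)$ vanish. Smooth fields are dense in $X$, so by
Lemma~\ref{lem:size} the same holds for $v=u_0$. The left side of
\eqref{eq:sob} is therefore
\[
 \delta\Bigl|\int W\cdot\psi(0)\Bigr|=\delta\Bigl|\int f\cdot\psi(0)\Bigr| .
\]
Taking the supremum over $f$ shows that $\cN(t)=CN(1+t)^\gamma/r$ controls the
adjoint waves of $u$ at $a$. This contradicts
Proposition~\ref{prop:growth}(ii) as $t\to\infty$.\hfill$\square$

\section{Conserved quantities}\label{sec:integrals}

Corollary~\ref{cor:integrals} is proved here. If $I(u_0)<\infty$ in part~(i),
the forward orbit of $u_0$ is bounded, and it is global by \eqref{eq:lwp}.
Theorems~\ref{thm:holder} and~\ref{thm:sobolev} then give the assertion.

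For part~(ii), let $\mathcal R$ be the set of data whose orbits are unbounded
in both time directions. It is residual by Theorem~\ref{thm:sobolev} and time
reversal. For $u_0\in B\cap\mathcal R$, choose $t_-<0<t_+$ and a neighbourhood
$U$ of $u_0$ such that $\|\Phi_{t_\pm}z\|_X>R+1$ for all $z\in U$. Let
$\rho:[0,\infty)\to[0,1]$ be continuous, equal to one on $[0,R]$ and zero on
$[R+1,\infty)$. For a continuous $\phi:X\to[0,1]$ supported in $U$, put
\begin{equation}\label{eq:I}
 I(v)=\int\phi(\Phi_tv)\,\rho\bigl(n(t,v)\bigr)\dd t,\qquad
 n(t,v)=\max_{\tau\text{ between }0\text{ and }t}\|\Phi_\tau v\|_X,
\end{equation}
with the integrand equal to zero outside the lifespan of $v$.

If the integrand is nonzero, then $\Phi_tv\in U$ and the arc back to $v$ has
norm below $R+1$. Hence $t_-<-t<t_+$, and $I$ is bounded. The integrand is
continuous in $v$ for each $t$. Inside the lifespan this follows from
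continuity of the flow. Outside it, the norm has already exceeded $R+1$, and
the same is true for nearby data. Dominated convergence shows that $I$ is
continuous.

Moving $v$ along an arc contained in $B$ shifts the time variable in
\eqref{eq:I} and does not change $\max(R,n)$. Thus $I$ is constant on such arcs.

Finally, the set $\{\Phi_tv_0:\ t_-\le-t\le t_+,\ n(t,v_0)\le R+1\}$ is compact
and does not contain $u_0$. Choose $\phi$ vanishing on it, with $\phi(u_0)=1$.
Then $I(v_0)=0<I(u_0)$.\hfill$\square$

\medskip
These first integrals are not functions of the classical ones. An orbit is a
$C^1$ curve in $L^2$, whereas the spatial translates of a generic field form a
three-dimensional manifold. Some translate $v_0$ of $u_0$ therefore lies off
its orbit. It has the same energy and momentum as $u_0$, and the same value of
every invariant of volume-preserving diffeomorphisms.

\section{Conclusions}

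In the H\"older spaces, an open and dense set of Euler flows on $\T^3$ leaves
every bounded set for good (Theorem~\ref{thm:holder}). In the Sobolev spaces
with $p\ne2$, a generic flow breaks down or grows at an algebraic rate along a
sequence of times (Theorem~\ref{thm:sobolev}). The absence of further local
conservation laws \cite{Shev} thus has a dynamical counterpart: no conserved
quantity of any kind keeps an open set of solutions bounded in these spaces.

The decisive estimate is \eqref{eq:mainF}. Its left side is monotone in time,
and its right side involves only the present time. It shows that the H\"older
norm of a solution with datum in $\cO$ grows at least linearly whenever the
deformation at the chosen particle stays bounded.

Some questions are not settled. The theorems do not decide whether the growth
takes finite or infinite time, and the exponents are not claimed to be
optimal. Data in $\cO$ have no regularity beyond $C^s$, and nothing is proved
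about genericity in the $C^\infty$ topology. The case $p=2$ also remains open,
because a multiplier on $L^2$ may be bounded and still have arbitrarily large
variation.

\begin{thebibliography}{99}\small
\bibitem{AS} T. Alazard and A. R. Said, Generic small-scale creation in the two-dimensional Euler equation, arXiv:2603.13079 (2026).
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772 (2026).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011, Chapter 7.
\bibitem{BT} C. Bardos and E. S. Titi, Loss of smoothness and energy conserving rough weak solutions for the 3d Euler equations, \emph{Discrete Contin. Dyn. Syst. Ser. S} 3 (2010), 185--197.
\bibitem{BB} J.-P. Bourguignon and H. Brezis, Remarks on the Euler equation, \emph{J. Funct. Anal.} 15 (1974), 341--363.
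\bibitem{CC} A. D. D. Craik and W. O. Criminale, Evolution of wavelike disturbances in shear flows, \emph{Proc. R. Soc. Lond. A} 406 (1986), 13--26.
\bibitem{dL} K. de Leeuw, On $L_p$ multipliers, \emph{Ann. Math.} 81 (1965), 364--379.
\bibitem{DE} T. D. Drivas and T. M. Elgindi, Singularity formation in the incompressible Euler equation in finite and infinite time, \emph{EMS Surv. Math. Sci.} 10 (2023), 1--100.
\bibitem{DEJ} T. D. Drivas, T. M. Elgindi and I.-J. Jeong, Twisting in Hamiltonian flows and perfect fluids, \emph{Invent. Math.} 238 (2024), 331--370.
\bibitem{EM} D. G. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, \emph{Ann. Math.} 92 (1970), 102--163.
\bibitem{Elg} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, \emph{Ann. Math.} 194 (2021), 647--727.
\bibitem{EPT} A. Enciso, D. Peralta-Salas and F. Torres de Lizaur, Helicity is the only integral invariant of volume-preserving transformations, \emph{Proc. Natl Acad. Sci. USA} 113 (2016), 2035--2040.
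\bibitem{FV} S. Friedlander and M. M. Vishik, Instability criteria for the flow of an inviscid incompressible fluid, \emph{Phys. Rev. Lett.} 66 (1991), 2204--2206.
\bibitem{Hani} Z. Hani, Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, \emph{Arch. Ration. Mech. Anal.} 211 (2014), 929--964.
\bibitem{Hor} L. H\"ormander, Estimates for translation invariant operators in $L^p$ spaces, \emph{Acta Math.} 104 (1960), 93--140.
\bibitem{KP} T. Kato and G. Ponce, Commutator estimates and the Euler and Navier--Stokes equations, \emph{Commun. Pure Appl. Math.} 41 (1988), 891--907.
\bibitem{KKP} B. Khesin, S. Kuksin and D. Peralta-Salas, KAM theory and the 3D Euler equation, \emph{Adv. Math.} 267 (2014), 498--522.
\bibitem{Koch} H. Koch, Transport and instability for perfect fluids, \emph{Math. Ann.} 323 (2002), 491--523.
\bibitem{LH} A. Lifschitz and E. Hameiri, Local stability conditions in fluid dynamics, \emph{Phys. Fluids A} 3 (1991), 2644--2651.
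\bibitem{MSY} A. Morgulis, A. Shnirelman and V. Yudovich, Loss of smoothness and inherent instability of 2D inviscid fluid flows, \emph{Commun. Partial Differ. Equ.} 33 (2008), 943--968.
\bibitem{Nad} N. S. Nadirashvili, Wandering solutions of the two-dimensional Euler equation, \emph{Funct. Anal. Appl.} 25 (1991), 220--221.
\bibitem{Olver} P. J. Olver, A nonlinear Hamiltonian structure for the Euler equations, \emph{J. Math. Anal. Appl.} 89 (1982), 233--250.
\bibitem{OAI} OpenAI, Finite time blowup for the Euler equation, preprint (2026).
\bibitem{Shev} A. Shevyakov, Local conservation laws, symmetries and Hamiltonian structure of three-dimensional incompressible Euler flow, arXiv:2609.23772 (2026).
\bibitem{Shn} A. Shnirelman, Evolution of singularities, generalized Liapunov function and generalized integral for an ideal incompressible fluid, \emph{Amer. J. Math.} 119 (1997), 579--608.
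\bibitem{Yud} V. I. Yudovich, On the loss of smoothness of the solutions of the Euler equations and the inherent instability of flows of an ideal fluid, \emph{Chaos} 10 (2000), 705--719.
\end{thebibliography}
\end{document}
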